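\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,mathrsfs,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\sgn{\operatorname{sgn}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\bR{{\mathbb R}}
\newcommand\bH{{\mathbb H}}
\newcommand\sC{{\mathscr C}}
\newcommand\sE{{\mathscr E}}
\newcommand\sI{{\mathscr I}}
\newcommand\sK{{\mathscr K}}
\newcommand\sL{{\mathscr L}}
\newcommand\sP{{\mathscr P}}
\newcommand\sS{{\mathscr S}}
\newcommand\re{{\mathrm e}}
\newcommand\rt{{\mathrm t}}
\newcommand\op{{\mathrm{op}}}
\newcommand\eps{\varepsilon}

\begin{document}

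\title[Blow-up threshold for the DS~I equation]
{The sharp blow-up threshold for the Davey--Stewartson~I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Davey--Stewartson~I equation with Hamiltonian boundary conditions is
studied in the energy space. Local well-posedness is proved for data of any
size, and the sharp threshold for global existence is found. Solutions of mass
less than $\sqrt3\,\pi$ are global, and blow-up occurs at this mass. More
generally, it is enough to bound the largest singular value of the scattering
data, which allows arbitrarily large mass. The nonnegative standing waves are
computed explicitly and shown to be unstable.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intr}

In this article we determine how large a solution of the
Davey--Stewartson~I (DS~I) equation must be before it can blow up. In
characteristic coordinates $(x,y)\in\bR^2$ the equation reads
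\begin{equation}\label{eq:DS}
  iq_t+q_{xx}+q_{yy}+(\partial_xm_1+\partial_ym_2)\,q=0,\qquad q(0)=q_0,
\end{equation}
where
\begin{equation}\label{eq:m}
\begin{aligned}
  m_1(x,y)&=\int_\bR\sgn(y-\eta)\,|q(x,\eta)|^2\,d\eta,\\
  m_2(x,y)&=\int_\bR\sgn(x-\xi)\,|q(\xi,y)|^2\,d\xi .
\end{aligned}
\end{equation}
Formulae~\eqref{eq:m} fix the boundary conditions for the mean flow by
inverting $\partial_x$ and $\partial_y$ skew-symmetrically. This is the choice
that makes the equation Hamiltonian, with Hamiltonian $E_1+E_2$, where
\begin{align*}
  E_1(q)&=\iint\bigl(|q_x|^2-\tfrac12|q|^2\partial_xm_1\bigr)\,dx\,dy,\\
  E_2(q)&=\iint\bigl(|q_y|^2-\tfrac12|q|^2\partial_ym_2\bigr)\,dx\,dy .
\end{align*}
The reflection $x\mapsto-x$ reverses the sign of the nonlinearity, so there is
no separate defocusing case. The equation is critical with respect to the mass
$\|q\|^2=\iint|q|^2$, and its nonlinearity loses a derivative. We have two
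tasks: to solve~\eqref{eq:DS} locally for all data in the energy space
$W_2^1(\bR^2)$, and to find the exact size of the data below which the solution
is global.

The Davey--Stewartson systems describe two-dimensional packets of water
waves~\cite{DS}, and DS~I arises when surface tension is strong~\cite{DR,AS}.
It is associated with the nonstationary Dirac system, whose inverse scattering
problem was solved by Nizhnik~\cite{Ni} for square integrable potentials by
triangular factorisation. If the boundary values of the mean flow are
\emph{prescribed}, then the scattering data obey a linear equation. This leads
to the dromions~\cite{BLMP,FSa} and to global solutions for rapidly decaying
data~\cite{Ni,FSu}. Under conditions~\eqref{eq:m} the boundary values depend on
the solution, and the evolution of the scattering data is no longer
linear~\cite{AMS}.

The study of elliptic--hyperbolic Davey--Stewartson systems by PDE methods
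began with Ghidaglia and Saut~\cite{GS}, who constructed weak solutions of small
mass. Local well-posedness in weighted Sobolev spaces was obtained for small
data by Linares and Ponce~\cite{LP} and without smallness by
Hayashi~\cite{Ha}. Global results for small regular data are due to Hayashi and
Hirata~\cite{HH} and Chihara~\cite{Ch}. These works mostly use one-sided
(radiation) conditions in place of~\eqref{eq:m}. For the defocusing DS~II
equation a complete theory in $L_2$ is available~\cite{NRT}. The
book~\cite{KS} surveys both equations.

What is known to us about the long-time behaviour of large solutions
of~\eqref{eq:DS}--\eqref{eq:m} is numerical. Frauendiener, Klein, and
Stoilov~\cite{FKS} computed an exponentially localised standing wave. They
conjectured that such a wave exists, that it is unstable, and that its mass is
the borderline between dispersion and blow-up. We prove the following.
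\begin{itemize}
\item Problem~\eqref{eq:DS} is locally well posed in $W^1_2(\bR^2)$, with
unconditional uniqueness (Theorem~\ref{thm:lwp}).
\item There is a conserved quantity $\mu(q)\le\|q\|^2$ such that the solution is
global whenever $\mu(q_0)<M_*:=\sqrt3\,\pi$. It scatters if, in addition, the
data have finite variance (Theorem~\ref{thm:main}). The condition on $\mu$
admits data of arbitrarily large mass (Corollary~\ref{cor:large}).
\item There is an explicit standing wave $Q$ of mass $M_*$. It is the only
nonnegative one up to translations and separate dilations of $x$ and $y$. The
data $\lambda Q$ scatter for $0<\lambda<1$ and blow up for $\lambda>1$, and some
solutions of mass exactly $M_*$ blow up (Theorem~\ref{thm:Q}).
\end{itemize}

Our starting point is an idea of Albeverio, Hryniv, and Mykytyuk~\cite{AHM}
(see also~\cite{Pu}). They recover the potential of a Dirac operator as the
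end-point value of the solution of Krein's equation. Positivity makes that
equation soluble, and the end-point value is continuous in a Lebesgue norm, so
that relations found for smooth data persist in the limit. We apply this scheme
with the convolution operator replaced by the Gram operator of the scattering
data. It converts~\eqref{eq:DS} into two independent one-dimensional problems.
A second factorisation of the same positive operator then turns each of them
into a quintic Schr\"odinger system with no loss of derivatives. The threshold
comes from a sharp inequality of Lieb--Thirring type for this system.

Section~\ref{sec:TO} constructs the two factorisations and derives the Krein
equation. The reduced evolution equations are obtained in
Section~\ref{sec:evol} and solved locally in Section~\ref{sec:loc}. Global
existence and blow-up are treated in Section~\ref{sec:glob}. The inequality just
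mentioned and some facts on linear propagators are placed in two appendices.

We write $\bH$ for the space $L_2(\bR)$ in the variable $y$, $\sI$ for its
identity operator, and $\sS_2$ for the Hilbert--Schmidt operators in it. For
$u,v\in\bH$, the symbol $v^*u$ is the scalar product and $uv^*$ is the operator
$w\mapsto(v^*w)u$. Functions on $\bR^2$ are regarded as $\bH$-valued functions
of $x$, and a prime means $\partial_x$. We put $Z^s:=W_2^s(\bR,\bH)$, so that
$Z^0=L_2(\bR^2)$; the norm of $Z^0$ is $\|\cdot\|$. Note that
\begin{equation}\label{eq:sup}
  \sup_x|v(x)|_\bH^2\le\|v\|\,\|v'\|,\qquad v\in Z^1 .
\end{equation}
Finally, $F^\rt(x,y):=F(y,x)$, and $\|F\|_\op$ is the norm of the integral
operator with kernel $F$.

\section{Transformation operators and the Krein equation}\label{sec:TO}

Let $\sP$ be the projection in $\sS_2$ that multiplies a kernel $b(y,\eta)$ by
the indicator of the set $\{\eta<y\}$. Thus
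\[
  \bigl(\sP(uv^*)w\bigr)(y)=u(y)\int_{-\infty}^y\bar v\,w\,d\eta .
\]
The range $\sS_2^+$ of $\sP$ is an algebra, and $\sP B^*=0$ for $B\in\sS_2^+$.
With $F\in Z^0$ we associate the operators
\[
  \tau_F(x):=\sI+\int_{-\infty}^xF(\xi)F(\xi)^*\,d\xi\ \ge\ \sI .
\]
We factorise $\tau_F$ in two ways. Let $\Pi$ stand either for $\sP$ or for
multiplication by $\frac12$. In both cases
\[
  \Pi(vv^*)+\Pi(vv^*)^*=vv^*,\qquad \|\Pi(vv^*)\|_{\sS_2}\le|v|_\bH^2 .
\]
For $\Pi=\sP$, the $L_2$ part of the next theorem is essentially due to
Nizhnik~\cite{Ni}.

\begin{theorem}\label{thm:fact}
For every $F\in Z^0$ there is exactly one $v\in Z^0$ such that $F=gv$, where $g$
solves
\begin{equation}\label{eq:g}
  g'=g\,\Pi(vv^*),\qquad g(-\infty)=\sI .
\end{equation}
Moreover,
\begin{itemize}
\item[(a)] $gg^*=\tau_F$;
\item[(b)] $F\mapsto v$ is a $C^1$-diffeomorphism of the real Hilbert space
$Z^0$, and $F\mapsto g-\sI$ is a $C^1$ map into the space of bounded continuous
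$\sS_2$-valued functions;
\item[(c)] $F\mapsto v$ is a homeomorphism of $Z^1$ and a bijection of $Z^2$.
\end{itemize}
\end{theorem}

\begin{proof}
For a given $v\in Z^0$ the coefficient in~\eqref{eq:g} belongs to
$L_1(\bR,\sS_2)$. Hence the Picard series converges, $g$ is invertible, and $g$
and $F=gv$ depend smoothly on~$v$. Also $(gg^*)'=gvv^*g^*=FF^*$, which is~(a).
The operator $l=g^{-1}$ satisfies
\begin{equation}\label{eq:l}
  l'=-\Pi\bigl(lF(lF)^*\bigr)\,l,\qquad l(-\infty)=\sI .
\end{equation}

Now let $F$ be given. Split $\bR$ into finitely many intervals on each of which
$\int|F|_\bH^2$ is less than a small absolute constant. Suppose that the initial
value $l_0\in\sI+\sS_2$ on such an interval has $\|l_0\|_\op\le1$. Then the
integral form of~\eqref{eq:l} is a contraction on the set
$\sup_x\|l-l_0\|_{\sS_2}\le1$. As far as the solution exists, put $v=lF$. Then
$l^{-1}$ solves~\eqref{eq:g} with this $v$, and so $l^*l=\tau_F^{-1}\le\sI$
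by~(a). The bound $\|l\|_\op\le1$ thus reproduces itself, and~\eqref{eq:l} has a
unique solution on $\bR$. The same partition serves for all nearby $F$, so the
solution is a $C^1$ function of~$F$. This proves the first claim and~(b).

Put $p=v'+\Pi(vv^*)v$. Then
\begin{equation}\label{eq:p}
  F'=gp,\qquad F''=g\bigl(p'+\Pi(vv^*)p\bigr).
\end{equation}
If either $v$ or $F$ lies in $Z^1$, then both are bounded by~\eqref{eq:sup}, and
both depend continuously on it in $L_2\cap L_\infty$. Now~(c) follows
from~\eqref{eq:p}.
\end{proof}

For $\Pi=\sP$ we denote the pair $(v,g)$ by $(q,h)$, write $q=\sK(F)$, and call
$F$ the \emph{scattering data} of $q$. For $\Pi=\frac12$ we denote the pair by
$(\psi,k)$ and write $\psi=\sL(F)$. By~(a), the operator $k^{-1}h$ is unitary
for every $x$, and
\begin{equation}\label{eq:rho}
  \rho_F(x):=F(x)^*\tau_F(x)^{-1}F(x)=|q(x)|_\bH^2=|\psi(x)|_\bH^2 .
\end{equation}
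For a unitary operator $W$ in $\bH$, uniqueness gives
\begin{equation}\label{eq:W}
  \sL(WF)=W\sL(F),\qquad \rho_{WF}=\rho_F .
\end{equation}

\begin{corollary}\label{cor:krein}
The function $R(x,\xi,\cdot):=h(x)^{-1}F(\xi)$ satisfies the Krein equation
\begin{equation}\label{eq:krein}
  R(x,\xi,y)+\int_{-\infty}^xR(x,s,y)
  \Bigl(\int_{-\infty}^y\overline{F(s,\eta)}F(\xi,\eta)\,d\eta\Bigr)ds=F(\xi,y),
\end{equation}
and $q(x,y)=R(x,x,y)$. In particular, if $F(x,y)=X_1(x)X_2(y)$, then
\begin{equation}\label{eq:rank1}
  q(x,y)=\frac{X_1(x)X_2(y)}
  {1+\int_{-\infty}^x|X_1|^2\int_{-\infty}^y|X_2|^2}.
\end{equation}
\end{corollary}

\begin{proof}
Both $h-\sI$ and $h^{-1}-\sI$ lie in $\sS_2^+$. Applying $\sP$ to the equality
$h^{-1}\tau_F-\sI=h^*-\sI$, we get
\[
  h(x)^{-1}-\sI=-\sP\int_{-\infty}^xR(x,s,\cdot)F(s)^*\,ds .
\]
Acting on $F(\xi)$ gives~\eqref{eq:krein}. For a product $F$ we have
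$R(x,\xi,y)=X_1(\xi)c(x,y)$, and~\eqref{eq:krein} determines $c$.
\end{proof}

The construction treats $x$ and $y$ differently, but the map $\sK$ does not.

\begin{theorem}\label{thm:sym}
The map $\sK$ commutes with transposition, with complex conjugation, and with
multiplication by $\re^{i\alpha(x)+i\beta(y)}$ for real $\alpha,\beta$. It is a
homeomorphism of $W_2^1(\bR^2)$ and a bijection of $W_2^2(\bR^2)$. If $q\ge0$,
then $F\ge q$.
\end{theorem}

\begin{proof}
The Picard series for $h$ gives $F=q+\sum_{n\ge1}F_n$, where
\[
  F_n(x_{n+1},y_{n+1})=\int\prod_{i+j=n+2}q(x_i,y_j)
  \prod_{i+j=n+1}\overline{q(x_i,y_j)}\ \prod_{i=1}^ndx_i\,dy_i .
\]
Here $i,j\ge1$, and the integral is taken over $x_1<\dots<x_{n+1}$,
$y_1<\dots<y_{n+1}$. This formula shows the three symmetries and the last claim.
A function $F$ belongs to $W_2^s(\bR^2)$ if and only if $F$ and $F^\rt$ belong to
$Z^s$, so the remaining claim follows from Theorem~\ref{thm:fact}(c).
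\end{proof}

\begin{definition}
For $q\in L_2(\bR^2)$ with scattering data $F$ we put
\[
  \mu(q):=\log\bigl(1+\|F\|_\op^2\bigr)=\log\|\tau_F(+\infty)\|_\op .
\]
\end{definition}

The three symmetries of Theorem~\ref{thm:sym} preserve $\mu$. Since
$\tau_F=kk^*$ and $\|k\|_\op\le\exp(\frac12\int\rho_F)$, we have
\begin{equation}\label{eq:mu}
  \mu(q)\le\|q\|^2 .
\end{equation}

Next we express $E_1$ in terms of $\psi$. Put $\rho=\rho_F$ and
$n(x,y)=\int_{-\infty}^y|q(x,\eta)|^2d\eta$. Then $m_1=2n-\rho$ and
$\sP(qq^*)q=nq$.

\begin{lemma}\label{lem:energy}
Assume that $F\in Z^1$. Then
\begin{equation}\label{eq:E}
  E_1(q)=\sE(\psi):=\|\psi'\|^2-\frac1{12}\int_\bR\rho^3\,dx,
\end{equation}
and, with $c=1+\frac12\|q\|^2$,
\begin{equation}\label{eq:equiv}
  c^{-1}\|q'\|\le\|\psi'\|\le c\,\|q'\| .
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:p} for the two choices of $\Pi$,
\[
  \psi'=k^{-1}F'-\tfrac12\rho\psi=k^{-1}h\bigl(q'+\tfrac12m_1q\bigr).
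\]
Hence $\|\psi'\|=\|q'+\frac12m_1q\|$. As $|m_1|\le\rho$,
inequality~\eqref{eq:sup} applied to $q$ and to $\psi$ gives~\eqref{eq:equiv}.
Further, $m_1$ increases from $-\rho$ to $\rho$ with $\partial_ym_1=2|q|^2$, so
that $\int m_1^2|q|^2dy=\rho^3/3$. Expanding the square and integrating the
cross term by parts in $x$, we obtain~\eqref{eq:E}.
\end{proof}

\section{Evolution of the scattering data}\label{sec:evol}

By~\eqref{eq:sup},
$\|(\partial_xm_1)q\|\le2\sup_x|q(x)|_\bH^2\,\|q'\|$, and the corresponding
trilinear bound holds as well. Hence the nonlinearity of~\eqref{eq:DS} is a
continuous map from $W_2^1(\bR^2)$ to $L_2(\bR^2)$. By a \emph{solution}
of~\eqref{eq:DS} on an interval $J\ni0$ we mean a function in
$C(J,W_2^1(\bR^2))$ that satisfies the equation in the sense of distributions.
The same convention applies to the equation
\begin{equation}\label{eq:F}
  iF_t+F_{xx}+F_{yy}=\bigl(\rho_F'(x)+\rho_{F^\rt}'(y)\bigr)F,
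\end{equation}
in which each prime refers to the argument shown. With $Z^1$ in place of
$W^1_2(\bR^2)$, it applies to the two one-dimensional equations
\begin{gather}
  iX_t+X''=\rho_X'X,\label{eq:X}\\
  i\psi_t+\psi''+A_\psi\psi=0,\qquad
  A_\psi(x):=\frac12\int_{-\infty}^x\bigl(|\psi|_\bH^2\bigr)'\,\psi\psi^*\,d\xi .
  \label{eq:psi}
\end{gather}
Their nonlinearities are also continuous from the solution space to $Z^0$.

We begin with smooth data. The first identity below is a form of the classical
evolution law for the scattering data~\cite{FSa}. The second is a
noncommutative version of the gauge transformation for the Eckhaus
equation~\cite{CE}.

\begin{lemma}\label{lem:ident}
Assume that $F\in Z^2$, and put $\dot F=i(F''-\rho_F'F)$. Then
\begin{align}
  d\sK(F)\dot F&=i\bigl(q''+(\partial_xm_1)q\bigr),\label{eq:dK}\\
  d\sL(F)\dot F&=i\bigl(\psi''+A_\psi\psi\bigr).\label{eq:dL}
\end{align}
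\end{lemma}

\begin{proof}
A dot will denote the derivative in the direction $\dot F$, which exists by
Theorem~\ref{thm:fact}(b). As $\rho=\rho_F$ is real,
\begin{equation}\label{eq:taudot}
  \dot\tau_F=i\int_{-\infty}^x(F''F^*-FF''^*)\,d\xi=i(F'F^*-FF'^*).
\end{equation}

Put $C=h^{-1}\dot h\in\sS_2^+$ and $p=h^{-1}F'=q'+nq$. From $hh^*=\tau_F$
and~\eqref{eq:taudot} we get $C+C^*=i(pq^*-qp^*)$, whence
$C=i\sP(pq^*-qp^*)$. Since $\dot q=h^{-1}\dot F-Cq$, formula~\eqref{eq:p} gives
\begin{align*}
  -i\dot q&=p'+\sP(qq^*)p-\rho'q-\sP(pq^*-qp^*)q\\
  &=p'-np-\rho'q+q\int_{-\infty}^y(\bar qp+\bar pq)\,d\eta .
\end{align*}
Here $p'-np=q''+n'q-n^2q$, and the integral equals $n'+n^2$. Thus
$-i\dot q=q''+(2n'-\rho')q$, which is~\eqref{eq:dK}.

Put $P=\psi\psi^*$ and $r=k^{-1}F'=\psi'+\frac12\rho\psi$. Write
$k^{-1}\dot k=S+iD$ with self-adjoint $S$ and $D$. As above,
\[
  S=\tfrac i2(r\psi^*-\psi r^*)=\tfrac i2(\psi'\psi^*-\psi\psi'^*).
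\]
Differentiating the equation $k'=\frac12kP$, we find
\[
  (S+iD)'+\tfrac12[P,S+iD]=\tfrac12\dot P .
\]
The skew-adjoint part of this relation is $iD'=-\frac12[P,S]$, and a direct
calculation gives $[P,S]=\frac i2(\rho'P-\rho P')$. As $D(-\infty)=0$,
\[
  D=\frac14\int_{-\infty}^x(\rho P'-\rho'P)\,d\xi=\tfrac14\rho P-A_\psi .
\]
Now $-i\dot\psi=r'+\frac12Pr-\rho'\psi+iS\psi-D\psi$, where
\begin{align*}
  r'&=\psi''+\tfrac12\rho'\psi+\tfrac12\rho\psi',&
  \tfrac12Pr&=\tfrac12(\psi^*\psi')\psi+\tfrac14\rho^2\psi,\\
  iS\psi&=\tfrac12(\psi'^*\psi)\psi-\tfrac12\rho\psi',&
  -D\psi&=A_\psi\psi-\tfrac14\rho^2\psi .
\end{align*}
Adding these and using $\rho'=\psi^*\psi'+\psi'^*\psi$, we get~\eqref{eq:dL}.
\end{proof}

Finite-energy solutions are now reached by a limiting procedure, as
in~\cite{AHM}.

\begin{theorem}\label{thm:conj}
A function $F$ solves~\eqref{eq:F} if and only if $\sK(F)$
solves~\eqref{eq:DS}. A function $X$ solves~\eqref{eq:X} if and only if $\sL(X)$
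solves~\eqref{eq:psi}.
\end{theorem}

\begin{proof}
Write~\eqref{eq:F} as $F_t=i\Delta F+N(F)$ and~\eqref{eq:DS} as
$q_t=i\Delta q+\tilde N(q)$. By Theorem~\ref{thm:sym} we may add
to~\eqref{eq:dK} its transposed version. This gives
\begin{equation}\label{eq:static}
  d\sK(F)\bigl(i\Delta F+N(F)\bigr)=i\Delta\sK(F)+\tilde N(\sK(F)),
  \qquad F\in W_2^2(\bR^2).
\end{equation}
Let $F$ solve~\eqref{eq:F}, and put $F_\eps=\re^{\eps\Delta}F$. Then $F_\eps$ is
continuous in $W_2^2$ and continuously differentiable in $L_2$, and
\[
  \partial_tF_\eps=i\Delta F_\eps+N(F_\eps)+f_\eps,\qquad
  f_\eps:=\re^{\eps\Delta}N(F)-N(F_\eps).
\]
By the chain rule and~\eqref{eq:static}, the function $q_\eps=\sK(F_\eps)$
satisfies
\[
  \partial_tq_\eps=i\Delta q_\eps+\tilde N(q_\eps)+d\sK(F_\eps)f_\eps .
\]
Let $\eps\to0$. Uniformly on compact time intervals, $F_\eps\to F$ and
$q_\eps\to\sK(F)$ in $W_2^1$, while $f_\eps\to0$ in $L_2$. The operators
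$d\sK(F_\eps)$ stay bounded in $L_2$ by Theorem~\ref{thm:fact}(b). Hence
$\sK(F)$ solves~\eqref{eq:DS}.

The map $\sK^{-1}$ has the same mapping properties and satisfies the identity
inverse to~\eqref{eq:static}, so the converse is proved in the same way. For the
second claim, replace $\sK$, $\Delta$, and $W_2^s(\bR^2)$ by $\sL$,
$\partial_x^2$, and $Z^s$, and use~\eqref{eq:dL}.
\end{proof}

\section{The local Cauchy problem}\label{sec:loc}

Equation~\eqref{eq:psi} loses no derivatives and can be solved by iteration.

\begin{lemma}\label{lem:psi}
For every $\psi_0\in Z^1$, equation~\eqref{eq:psi} has a unique maximal
solution, and this solution depends continuously on $\psi_0$. The quantities
$\|\psi\|$ and $\sE(\psi)$ are conserved, and $\|\psi'(t)\|\to\infty$ at a
finite end-point of the interval of existence.
\end{lemma}

\begin{proof}
Put $\rho=|\psi|_\bH^2$. We have
\[
  \|A_\psi(x)\|_\op\le\frac12\int|\rho'|\rho\le C\|\psi\|_{Z^1}^4,\qquad
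  (A_\psi\psi)'=A_\psi\psi'+\tfrac12\rho\rho'\psi .
\]
The same bounds hold for the associated five-linear map. Hence
$\psi\mapsto A_\psi\psi$ is Lipschitz on bounded subsets of $Z^1$. Since
$\re^{it\partial_x^2}$ is a unitary group in $Z^1$, the contraction principle
gives existence, uniqueness, continuous dependence, and the blow-up alternative
for the $Z^1$-norm.

The operators $A_\psi(x)$ are self-adjoint. Therefore $\rho_t=-2j'$ with
$j=\Im(\psi^*\psi')$, and $\|\psi\|$ is constant. As $\rho$ is continuous in
$W_2^1(\bR)$ and continuously differentiable in $W_2^{-1}(\bR)$,
\[
  \frac1{12}\frac d{dt}\int\rho^3=-\frac12\langle j',\rho^2\rangle
  =\int\rho\rho'j .
\]
The function $\re^{-it\partial_x^2}\psi$ is continuously differentiable in
$Z^1$, and so
\[
  \frac d{dt}\|\psi'\|^2=2\Re\int i\,\psi'^*(A_\psi\psi)'=\int\rho\rho'j .
\]
Thus $\sE(\psi)$ is constant.
\end{proof}

\begin{theorem}\label{thm:lwp}
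For every $q_0\in W_2^1(\bR^2)$, problem~\eqref{eq:DS} has a unique maximal
solution $q\in C(J,W_2^1(\bR^2))$. It has the following properties:
\begin{itemize}
\item[(a)] $\|q\|$, $E_1(q)$, $E_2(q)$, and all singular values of the
scattering data are conserved; in particular, so is $\mu(q)$;
\item[(b)] $\|\nabla q(t)\|\to\infty$ at a finite end-point of $J$;
\item[(c)] for a compact interval $J'\subset J$, the solutions with data close
to $q_0$ exist on $J'$ and depend continuously on the data in
$C(J',W_2^1(\bR^2))$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $F_0=\sK^{-1}(q_0)$. By Lemma~\ref{lem:psi} and Theorem~\ref{thm:conj},
equation~\eqref{eq:X} has unique maximal solutions $X^{(1)}$ and $X^{(2)}$ with
data $F_0$ and $F_0^\rt$. Let $J$ be the intersection of their intervals of
existence. The real functions $u_j=\rho'_{X^{(j)}}$ belong to $C(J,L_2(\bR))$.
Let $U_j(t)$ be the unitary propagators of $-\partial^2+u_j(t)$ described in
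Proposition~\ref{pro:B}, and put
\begin{equation}\label{eq:Ft}
  F(t)=\bigl(U_1(t)\otimes U_2(t)\bigr)F_0 .
\end{equation}
By that proposition, $X^{(1)}=(U_1\otimes\sI)F_0$ and
$X^{(2)}=(U_2\otimes\sI)F_0^\rt$. Hence
\begin{equation}\label{eq:FX}
  F=(\sI\otimes U_2)X^{(1)},\qquad F^\rt=(\sI\otimes U_1)X^{(2)} .
\end{equation}
It follows that $F$ and $F^\rt$ belong to $C(J,Z^1)$, and~\eqref{eq:W} gives
$\rho_F'=u_1$ and $\rho'_{F^\rt}=u_2$. By Proposition~\ref{pro:B}, $F$
solves~\eqref{eq:F}. Thus $q=\sK(F)$ solves~\eqref{eq:DS}.

Conversely, let $q$ be any solution, with scattering data $F$. Put
$u_1=\rho_F'$ and $u_2=\rho'_{F^\rt}$. Then $F$ solves~\eqref{eq:F} and so has
the form~\eqref{eq:Ft}. Define $X^{(j)}$ by~\eqref{eq:FX}. These functions are
continuous in $Z^1$, and they solve~\eqref{eq:X} by~\eqref{eq:W} and
Proposition~\ref{pro:B}. They are therefore determined by $F_0$, and then so are
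$u_j$, $F$, and $q$. This proves uniqueness and the maximality of $J$.

By~\eqref{eq:Ft}, the singular values of $F$ are constant. By~\eqref{eq:FX}
and~\eqref{eq:W}, the functions $\sL(F)$ and $\sL(F^\rt)$ differ from the
solutions $\sL(X^{(j)})$ of~\eqref{eq:psi} by unitary operators in $\bH$.
Hence~(a) and~(b) follow from Lemmas~\ref{lem:psi} and~\ref{lem:energy}.
Finally, $X^{(j)}$, $u_j$, and $U_j$ depend continuously on $F_0$, so
that~\eqref{eq:FX} and Theorem~\ref{thm:sym} give~(c).
\end{proof}

\section{The global Cauchy problem}\label{sec:glob}

In this section we prove that solutions below the threshold are global, and then
that the threshold is sharp. Put $z=(x,y)$ and
\[
  \Sigma:=\{f\in W_2^1(\bR^2)\mid |z|f\in L_2(\bR^2)\}.
\]
We shall use the pseudoconformal transformation in the way familiar from the
mass-critical Schr\"odinger equation~\cite{Caz}. For $1+\eps t>0$ it is given by
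\[
  (\sC_\eps q)(t,z)=\frac1{1+\eps t}
  \exp\Bigl(\frac{i\eps|z|^2}{4(1+\eps t)}\Bigr)\,
  q\Bigl(\frac t{1+\eps t},\frac z{1+\eps t}\Bigr).
\]

\begin{lemma}\label{lem:vir}
Assume that $q$ solves~\eqref{eq:DS} on $J$ and that $q_0\in\Sigma$. Then
$q\in C(J,\Sigma)$, and $\sC_\eps q$ is a solution wherever it is defined.
Moreover,
\begin{equation}\label{eq:vir}
  \|xq(t)\|^2=\|xq_0\|^2+4t\,\Im\iint x\,\bar q_0\,\partial_xq_0+4t^2E_1(q_0),
\end{equation}
and likewise for $y$ and $E_2$. In particular, $J$ is bounded if $E_1(q_0)<0$ or
$E_2(q_0)<0$.
\end{lemma}

\begin{proof}
The potential in~\eqref{eq:DS} is real. Hence, for $w=\min(|z|,L)$,
\[
  \frac d{dt}\|wq\|^2=4\Im\iint w\bar q\,\nabla w\cdot\nabla q ,
\]
and $\|wq(t)\|$ is locally Lipschitz, uniformly in $L$. Letting $L\to\infty$, we
see that $|z|q(t)$ is weakly continuous and has continuous norm. Thus
$q\in C(J,\Sigma)$.

The map $\sC_\eps$ sends a solution of $iq_t+\Delta q+Vq=0$ to a solution of the
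equation with the potential $(1+\eps t)^{-2}V$, taken at the transformed point.
The density $|q|^2$ transforms by the same rule. The operator
$|q|^2\mapsto\partial_xm_1+\partial_ym_2$ is linear and commutes with dilations,
so $\sC_\eps q$ solves~\eqref{eq:DS}.

Put $G(t)=\Im\iint x\bar qq_x$ and $E_1=E_1(q_0)$. Fix $t\in J$ and let $\eps$
be small. Conservation of $E_1$ for $\sC_\eps q$ between the times $0$ and
$t/(1-\eps t)$ reads
\[
  (1-\eps t)^2E_1+\eps(1-\eps t)G(t)+\tfrac{\eps^2}4\|xq(t)\|^2
  =E_1+\eps G(0)+\tfrac{\eps^2}4\|xq_0\|^2 .
\]
Comparison of the coefficients of $\eps$ and $\eps^2$ gives~\eqref{eq:vir}.
\end{proof}

The next theorem is the central result of the paper. Recall that
$M_*=\sqrt3\,\pi$.

\begin{theorem}\label{thm:main}
Assume that $q_0\in W_2^1(\bR^2)$ and $\mu(q_0)<M_*$; this holds, in particular,
if $\|q_0\|^2<M_*$. Then the solution of~\eqref{eq:DS} is global, and
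\begin{equation}\label{eq:bound}
  \sup_{t\in\bR}\|\nabla q(t)\|^2\le
  \frac{(1+\frac12\|q_0\|^2)^2}{1-\mu(q_0)^2/M_*^2}\,
  \bigl(E_1(q_0)+E_2(q_0)\bigr).
\end{equation}
If, in addition, $q_0\in\Sigma$, then
\[
  \|q(t)\|_{L_p}\le C_p(1+|t|)^{2/p-1},\qquad 2\le p<\infty,
\]
and there are $q_\pm\in L_2(\bR^2)$ such that
$\|q(t)-\re^{it\Delta}q_\pm\|\to0$ as $t\to\pm\infty$.
\end{theorem}

\begin{proof}
Let $F$ be the scattering data of $q(t)$, and put $\psi=\sL(F)$. Since
$kk^*=\tau_F$, the number $M$ in Proposition~\ref{pro:A} equals
$\mu(q(t))=\mu(q_0)$. That proposition and~\eqref{eq:E} give
\[
  E_1(q_0)=\sE(\psi)\ge\Bigl(1-\frac{\mu(q_0)^2}{3\pi^2}\Bigr)\|\psi'\|^2 .
\]
By~\eqref{eq:equiv}, this bounds $\|q_x(t)\|$. The same argument applies to
$q^\rt$, because $\mu(q^\rt)=\mu(q)$. We obtain~\eqref{eq:bound} on $J$, and
$J=\bR$ by Theorem~\ref{thm:lwp}(b). The sufficiency of the mass condition
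follows from~\eqref{eq:mu}.

Let $q_0\in\Sigma$. The function $v_0=\re^{-i|z|^2/4}q_0$ lies in $\Sigma$, and
$\mu(v_0)=\mu(q_0)$ by Theorem~\ref{thm:sym}. Hence the solution $v$ with data
$v_0$ is global, and $q=\sC_1v$ for $t\ge0$ by uniqueness. With
$s=t/(1+t)\in[0,1)$,
\[
  \|q(t)\|_{L_p}=(1+t)^{2/p-1}\|v(s)\|_{L_p},
\]
and the last norm is bounded by the Sobolev embedding. The image of the free
solution $\re^{i(s-1)\Delta}v(1)$ under $\sC_1$ is a free solution
$\re^{it\Delta}q_+$. Therefore
\[
  \|q(t)-\re^{it\Delta}q_+\|=\|v(s)-\re^{i(s-1)\Delta}v(1)\|\to0,
  \qquad t\to+\infty .
\]
For negative times, apply this to the solution $\overline{q(-t)}$.
\end{proof}

Mass above $M_*$ does not force blow-up, as the next statement shows.

\begin{corollary}\label{cor:large}
For every $b>0$ there is $\delta>0$ such that $\mu(q_0)<M_*$ whenever
$\|q_0\|\le b$ and $\|q_0\|_\op\le\delta$. In particular, for every $f\in\Sigma$
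and all sufficiently large $L$, the solution with data $\re^{iLxy}f$ is global
and scatters.
\end{corollary}

\begin{proof}
Put $Y(x)=\sP\int_{-\infty}^xq_0q_0^*\,d\xi$, so that
$\|Y(x)\|_{\sS_2}\le\delta b$ and $h'=hY'$. Integration by parts gives
\[
  h(x)-\sI=h(x)Y(x)-\int_{-\infty}^xhY'Y\,d\xi .
\]
As $\int\|Y'\|_\op\le b^2$ and $\|h\|_\op\le\re^{b^2}$, we get
\[
  \re^{\mu(q_0)/2}=\|h(+\infty)\|_\op\le1+\delta b(1+b^2)\re^{b^2},
\]
which proves the first claim. Next, $\|\re^{iLxy}f\|_\op\to0$ as $L\to\infty$.
For $f=f_1(x)f_2(y)$ with bounded factors this follows from Plancherel's
theorem, and the general case follows by density in $L_2$.
\end{proof}

To prove sharpness, we show that DS~I contains the focusing quintic Schr\"odinger
equation on the line,
\begin{equation}\label{eq:quintic}
  i\phi_t+\phi''+\tfrac14|\phi|^4\phi=0 .
\end{equation}

\begin{theorem}\label{thm:sep}
Assume that $\phi_1,\phi_2\in C(J,W_2^1(\bR))$ solve~\eqref{eq:quintic} and have
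the same mass $\int|\phi_j|^2=M>0$. Put
$\sigma_j(t,x)=\int_{-\infty}^x|\phi_j(t,\xi)|^2d\xi$. Then
\begin{equation}\label{eq:sep}
  q=\frac{\sqrt{\re^M-1}\;\phi_1(t,x)\,\phi_2(t,y)\,
  \re^{(\sigma_1(t,x)+\sigma_2(t,y))/2}}
  {\re^M-1+(\re^{\sigma_1(t,x)}-1)(\re^{\sigma_2(t,y)}-1)}
\end{equation}
solves~\eqref{eq:DS} on $J$, and $\|q\|^2=\mu(q)=M$.
\end{theorem}

\begin{proof}
Let $e\in\bH$ be a unit vector and $\psi=\phi_je$. Then
\[
  k=\sI+(\re^{\sigma_j/2}-1)ee^*,\qquad
  A_\psi\psi=\tfrac14|\phi_j|^4\psi .
\]
Thus $\psi$ solves~\eqref{eq:psi}, and $\sL^{-1}(\psi)=X_je$ with
$X_j=\re^{\sigma_j/2}\phi_j$. By Theorem~\ref{thm:conj},
\[
  i\partial_tX_j+X_j''=(|\phi_j|^2)'X_j .
\]
Also $\int_{-\infty}^x|X_j|^2=\re^{\sigma_j}-1$. Put
$F=(\re^M-1)^{-1/2}X_1(x)X_2(y)$. At each time $F$ is $X_1$ times a unit vector
of $\bH$, so $\rho_F=|\phi_1|^2$. Likewise $\rho_{F^\rt}=|\phi_2|^2$. Hence $F$
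solves~\eqref{eq:F}, and~\eqref{eq:rank1} turns $\sK(F)$ into~\eqref{eq:sep}.
Finally, $\|q\|^2=\int\rho_F=M$ and $\|F\|_\op^2=\re^M-1$.
\end{proof}

Equation~\eqref{eq:quintic} has the solution $\re^{it}\varphi$, where
\[
  \varphi(x)=\frac{12^{1/4}}{\sqrt{\cosh2x}},\qquad
  \sigma(x):=\int_{-\infty}^x\varphi^2=\sqrt{12}\,\arctan\re^{2x}.
\]
Its mass is $\sigma(+\infty)=M_*$. We put
\[
  Q(x,y):=\frac{\sqrt{\re^{M_*}-1}\;\varphi(x)\varphi(y)\,
  \re^{(\sigma(x)+\sigma(y))/2}}
  {\re^{M_*}-1+(\re^{\sigma(x)}-1)(\re^{\sigma(y)}-1)}
\]
and $Q_{a,b}(x,y):=\sqrt{ab}\,Q(ax,by)$ for $a,b>0$. These functions are
positive and decay exponentially.

\begin{theorem}\label{thm:Q}
\begin{itemize}
\item[(a)] The function $\re^{i(a^2+b^2)t}Q_{a,b}$ solves~\eqref{eq:DS}, and
$\|Q_{a,b}\|^2=\mu(Q_{a,b})=M_*$.
\item[(b)] There is a solution with $\|q\|^2=\mu(q)=M_*$ that blows up in finite
time. Thus the constant $M_*$ in Theorem~\ref{thm:main} is sharp both for the
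mass and for $\mu$.
\item[(c)] The solution with data $\lambda Q_{a,b}$ is global and scatters if
$0<\lambda<1$. It blows up in both time directions if $\lambda>1$.
\item[(d)] If $\re^{i\omega t}q_0$ solves~\eqref{eq:DS}, where $\omega\in\bR$,
$q_0\ge0$, and $q_0\ne0$, then $q_0$ is a translate of some $Q_{a,b}$ with
$a^2+b^2=\omega$.
\end{itemize}
\end{theorem}

\begin{proof}
For~(a), apply Theorem~\ref{thm:sep} to
$\phi_1=\re^{ia^2t}\sqrt a\,\varphi(ax)$ and
$\phi_2=\re^{ib^2t}\sqrt b\,\varphi(by)$.

The solution $\sC_{-1}(\re^{2it}Q)$ has mass $M_*$ and concentrates at the
origin as $t\to1$. Its data $\re^{-i|z|^2/4}Q$ have $\mu=M_*$ by
Theorem~\ref{thm:sym}. This proves~(b).

For $\lambda<1$, claim~(c) follows from Theorem~\ref{thm:main}. The variance of a
standing wave is constant, so $E_1(Q_{a,b})=0$ by~\eqref{eq:vir}. Hence
\[
  E_1(\lambda Q_{a,b})=\lambda^2(1-\lambda^2)\|\partial_xQ_{a,b}\|^2<0
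  \qquad\text{for }\lambda>1,
\]
and Lemma~\ref{lem:vir} applies.

To prove~(d), put $F=\sK^{-1}(q_0)$. By Theorem~\ref{thm:sym}, $F\ge0$, and
$\re^{i\omega t}F$ solves~\eqref{eq:F}. Thus $F\in W_2^2(\bR^2)$ and
\[
  (H_1\otimes\sI+\sI\otimes H_2)F=-\omega F,
\]
where $H_1=-\partial^2+\rho_F'$ and $H_2=-\partial^2+\rho'_{F^\rt}$ have
potentials in $L_2(\bR)$. The operators $\re^{-H_j}$ have strictly positive
kernels, and hence so does $T=\re^{-H_1}\otimes\re^{-H_2}$. From
$TF=\re^\omega F$ we get $F>0$, and Schur's test gives $\|T\|_\op=\re^\omega$.
Therefore $F$ lies in the tensor product of the ground-state spaces of $H_1$ and
$H_2$. These spaces are one-dimensional~\cite[Sect.~XIII.12]{RS}, so
$F=X_1(x)X_2(y)$ with $X_j>0$, $H_jX_j=\lambda_jX_j$, and
$\lambda_1+\lambda_2=-\omega$.

It follows that $\re^{-i\lambda_1t}F$ solves~\eqref{eq:X}. As in the proof of
Theorem~\ref{thm:sep}, $\sL(F)=\phi_1e$ with a unit vector $e$ and $\phi_1>0$.
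By Theorem~\ref{thm:conj},
\[
  \phi_1''+\tfrac14\phi_1^5=-\lambda_1\phi_1 .
\]
This equation has a positive solution in $W_2^1(\bR)$ only if
$-\lambda_1=a^2>0$, and the solution is then a translate of
$\sqrt a\,\varphi(ax)$. The same holds in the variable $y$, with
$-\lambda_2=b^2$. Hence $F$ coincides with the scattering data of a translate of
$Q_{a,b}$.
\end{proof}

\begin{remark}
By~\eqref{eq:equiv}, the norms $\|q_x\|$ and $\|q_y\|$ of the
solution~\eqref{eq:sep} are comparable to the $L_2$-norms of $\phi_1'$ and
$\phi_2'$. Every blow-up regime of~\eqref{eq:quintic} therefore occurs for DS~I:
take $\phi_1=\phi_2$. This includes the log--log regime of Merle and
Rapha\"el~\cite{MR}. If $\phi_1$ is a blow-up solution of mass $M_*$ and
$\phi_2=\re^{it}\varphi$, then $\|q_x\|$ blows up while $\|q_y\|$ stays bounded.
\end{remark}

We have proved scattering only for data of finite variance. Whether all
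solutions with $\mu<M_*$ scatter, and whether the theory extends to data in
$L_2(\bR^2)$, is not decided here.

\appendix

\section{An inequality of Lieb--Thirring type}\label{app:LT}

For scalar functions the inequality below is the sharp Gagliardo--Nirenberg
inequality on the line~\cite{We}. For small $\psi$ it reduces to the
one-dimensional Lieb--Thirring inequality with the one-particle constant, which
we do not claim as new. The use of the accumulated mass in that problem goes
back to Benguria and Loss~\cite{BL}, who treated two functions. As we recall it,
the general case was settled by Read and Schulz~\cite{ReS} by means of the
accumulated Gram matrix. We borrow this idea and apply it to the ordered
exponential $k$; no result of those papers is used.

\begin{proposition}\label{pro:A}
Assume that $\psi\in Z^1$ and that $k'=\frac12k\psi\psi^*$, $k(-\infty)=\sI$.
Put $\rho=|\psi|_\bH^2$ and $M=\log\|k(+\infty)\|_\op^2$. Then
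\[
  \int_\bR\rho^3\,dx\le\frac{4M^2}{\pi^2}\,\|\psi'\|^2 .
\]
\end{proposition}

\begin{proof}
Both sides are continuous in $Z^1$, so we may assume that $\psi\ne0$ and that
$\bH$ is finite-dimensional. Put $P=\psi\psi^*$ and $\Lambda=k^*k$. Then
\[
  \Lambda'=\tfrac12(P\Lambda+\Lambda P).
\]
The matrix $kk^*$ increases with $x$ and has the same spectrum as $\Lambda$.
Hence this spectrum lies in $[1,\re^M]$, and $M>0$. Fix $0<\nu<\pi/(2M)$, and put
\[
  \Theta=\tfrac12\bigl(\tfrac\pi2-\nu M\bigr)\sI+\nu\log\Lambda .
\]
The spectrum of $\Theta$ stays in a compact subset of $(0,\pi/2)$. The function
\[
  \Phi=\frac\nu2\,(\psi\otimes\psi)^*
  \cot(\Theta\otimes\sI+\sI\otimes\Theta)\,(\psi\otimes\psi)
\]
is therefore locally absolutely continuous and tends to zero at $\pm\infty$.

We compute $\Phi'$ at a point $x$ in an orthonormal eigenbasis of $\Lambda(x)$.
Let $\re^{s_i}$ and $\theta_i$ be the eigenvalues of $\Lambda(x)$ and
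$\Theta(x)$. Let $\psi_i$ and $\psi_i'$ be the components of $\psi(x)$ and
$\psi'(x)$, and put
\[
  p_i=|\psi_i|^2,\qquad a_j=\frac\nu2\sum_ip_i\cot(\theta_i+\theta_j).
\]
In such a basis, the derivative of a matrix function is obtained by multiplying
the entries of the derivative of the matrix by the divided differences of the
function~\cite[Theorem~V.3.3]{Bh}. This gives first
\[
  \Theta'_{il}=\nu\,c_{il}\,\psi_i\bar\psi_l,\qquad
  c_{il}=\frac{(s_i-s_l)/2}{\tanh\bigl((s_i-s_l)/2\bigr)}\ge1 .
\]
With $\alpha=\theta_i+\theta_j$ and $\beta=\theta_l+\theta_j$, it gives next
\[
  \Phi'=4\Re\sum_ja_j\bar\psi_j\psi_j'
  +\nu^2\sum_{i,j,l}c_{il}\,\frac{\cot\alpha-\cot\beta}{\alpha-\beta}\,p_ip_jp_l .
\]
Quotients with coinciding arguments are understood as limits. Since
$d=\alpha-\beta\in(-\pi/2,\pi/2)$, we have $c_{il}\,(\sin d)/d\ge\cos d$. Hence
\[
  c_{il}\,\frac{\cot\alpha-\cot\beta}{\alpha-\beta}
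  =-\frac{c_{il}\sin d}{d\,\sin\alpha\sin\beta}
  \le-\frac{\cos d}{\sin\alpha\sin\beta}=-1-\cot\alpha\cot\beta .
\]
The second term in $\Phi'$ is thus at most $-\nu^2\rho^3-4\sum_ja_j^2p_j$. The
first is at most $|\psi'|_\bH^2+4\sum_ja_j^2p_j$. Therefore
\[
  \Phi'\le|\psi'|_\bH^2-\nu^2\rho^3 .
\]
It remains to integrate over $\bR$ and let $\nu\to\pi/(2M)$.
\end{proof}

\section{Propagators with square integrable potentials}\label{app:prop}

We record the standard facts used in Section~\ref{sec:loc}; cf.~\cite{Ya}.

\begin{proposition}\label{pro:B}
For a real $u\in C(J,L_2(\bR))$, the equation $if_t=-f''+uf$ has a strongly
continuous unitary propagator $U(t)$ with $U(0)=\sI$. It depends continuously on
$u$ in the operator norm, uniformly on compact time intervals.

Let $U_1,U_2$ correspond to $u_1,u_2$. A function $F\in C(J,W_2^1(\bR^2))$
solves
\begin{equation}\label{eq:lin}
  iF_t+\Delta F=(u_1(t,x)+u_2(t,y))F
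\end{equation}
if and only if $F(t)=(U_1(t)\otimes U_2(t))F(0)$. A function $X\in C(J,Z^1)$
solves $iX_t+X''=u_1X$ if and only if $X(t)=(U_1(t)\otimes\sI)X(0)$.
\end{proposition}

\begin{proof}
We may assume that $J$ is compact. For an interval $J'\subset J$,
\[
  \|uf\|_{L_{8/7}(J',L_{4/3})}\le|J'|^{3/4}\,\|u\|_{C(J,L_2)}\,
  \|f\|_{L_8(J',L_4)} .
\]
By the Strichartz estimates~\cite{Caz}, the Duhamel equation is solved on short
intervals by contraction in $C(J',L_2)\cap L_8(J',L_4)$. The resulting operators
$U(t)$ are locally Lipschitz in $u$. They are unitary for bounded $u$, and hence
for all $u$.

Let $u_j^\eps$ be spatial mollifications of $u_j$, and let $U_j^\eps$ be their
propagators. Suppose that $F$ solves~\eqref{eq:lin}. Then it solves the equation
with the bounded potential $u_1^\eps+u_2^\eps$ up to an error that tends to zero
in $C(J,L_2)$, by~\eqref{eq:sup}. Duhamel's formula gives
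$F=\lim(U_1^\eps\otimes U_2^\eps)F(0)=(U_1\otimes U_2)F(0)$.

Conversely, the functions $F^\eps=(U_1^\eps\otimes U_2^\eps)F(0)$ solve the
mollified equation and converge in $C(J,L_2)$. The products $u_j^\eps F^\eps$
then converge in $L_{1,\mathrm{loc}}$, so the limit solves~\eqref{eq:lin}. The
claim for $X$ is proved in the same way.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS} M.~J.~Ablowitz, S.~V.~Manakov, and C.~L.~Schultz, \emph{On the
boundary conditions of the Davey--Stewartson equation}, Phys. Lett. A
\textbf{148} (1990), 50--52.

\bibitem{AS} M.~J.~Ablowitz and H.~Segur, \emph{On the evolution of packets of
water waves}, J. Fluid Mech. \textbf{92} (1979), 691--715.

\bibitem{AHM} S.~Albeverio, R.~Hryniv, and Ya.~Mykytyuk, \emph{Inverse spectral
problems for Dirac operators with summable potentials}, Russ. J. Math. Phys.
\textbf{12} (2005), 406--423; arXiv:math/0701158.

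\bibitem{BL} R.~D.~Benguria and M.~Loss, \emph{Connection between the
Lieb--Thirring conjecture for Schr\"odinger operators and an isoperimetric
problem for ovals on the plane}, Contemp. Math. \textbf{362} (2004), 53--61.

\bibitem{Bh} R.~Bhatia, \emph{Matrix Analysis}, Springer, New York, 1997.

\bibitem{BLMP} M.~Boiti, J.~Leon, L.~Martina, and F.~Pempinelli,
\emph{Scattering of localized solitons in the plane}, Phys. Lett. A \textbf{132}
(1988), 432--439.

\bibitem{CE} F.~Calogero and W.~Eckhaus, \emph{Nonlinear evolution equations,
rescalings, model PDEs and their integrability.~I}, Inverse Problems \textbf{3}
(1987), 229--262.

\bibitem{Caz} T.~Cazenave, \emph{Semilinear Schr\"odinger Equations}, Amer.
Math. Soc., Providence, RI, 2003.

\bibitem{Ch} H.~Chihara, \emph{The initial value problem for the
elliptic-hyperbolic Davey--Stewartson equation}, J. Math. Kyoto Univ.
\textbf{39} (1999), 41--66.

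\bibitem{DS} A.~Davey and K.~Stewartson, \emph{On three-dimensional packets of
surface waves}, Proc. Roy. Soc. London A \textbf{338} (1974), 101--110.

\bibitem{DR} V.~D.~Djordjevic and L.~G.~Redekopp, \emph{On two-dimensional
packets of capillary-gravity waves}, J. Fluid Mech. \textbf{79} (1977),
703--714.

\bibitem{FSa} A.~S.~Fokas and P.~M.~Santini, \emph{Dromions and a boundary value
problem for the Davey--Stewartson~1 equation}, Physica D \textbf{44} (1990),
99--130.

\bibitem{FSu} A.~S.~Fokas and L.-Y.~Sung, \emph{On the solvability of the
$N$-wave, Davey--Stewartson and Kadomtsev--Petviashvili equations}, Inverse
Problems \textbf{8} (1992), 673--708.

\bibitem{FKS} J.~Frauendiener, C.~Klein, and N.~Stoilov, \emph{Numerical study
of Davey--Stewartson~I systems}, Stud. Appl. Math. \textbf{149} (2022), 76--94.

\bibitem{GS} J.-M.~Ghidaglia and J.-C.~Saut, \emph{On the initial value problem
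for the Davey--Stewartson systems}, Nonlinearity \textbf{3} (1990), 475--506.

\bibitem{Ha} N.~Hayashi, \emph{Local existence in time of solutions to the
elliptic-hyperbolic Davey--Stewartson system without smallness condition on the
data}, J. Anal. Math. \textbf{73} (1997), 133--164.

\bibitem{HH} N.~Hayashi and H.~Hirata, \emph{Global existence and asymptotic
behaviour in time of small solutions to the elliptic-hyperbolic
Davey--Stewartson system}, Nonlinearity \textbf{9} (1996), 1387--1409.

\bibitem{KS} C.~Klein and J.-C.~Saut, \emph{Nonlinear Dispersive Equations:
Inverse Scattering and PDE Methods}, Springer, Cham, 2021.

\bibitem{LP} F.~Linares and G.~Ponce, \emph{On the Davey--Stewartson systems},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993), 523--548.

\bibitem{MR} F.~Merle and P.~Rapha\"el, \emph{On a sharp lower bound on the
blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer.
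Math. Soc. \textbf{19} (2006), 37--90.

\bibitem{NRT} A.~Nachman, I.~Regev, and D.~Tataru, \emph{A nonlinear Plancherel
theorem with applications to global well-posedness for the defocusing
Davey--Stewartson equation and to the inverse boundary value problem of
Calder\'on}, Invent. Math. \textbf{220} (2020), 395--451.

\bibitem{Ni} L.~P.~Nizhnik, \emph{Inverse Scattering Problems for Hyperbolic
Equations}, Naukova Dumka, Kiev, 1991 (in Russian).

\bibitem{Pu} D.~V.~Puyda, \emph{Inverse spectral problems for Dirac operators
with summable matrix-valued potentials}, arXiv:1205.2250.

\bibitem{ReS} L.~Read and M.~R.~Schulz, preprint on the sharp one-dimensional
Lieb--Thirring inequality for the sum of eigenvalues, 2026 (cited from memory).

\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical
Physics.~IV}, Academic Press, New York, 1978.

\bibitem{We} M.~I.~Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp
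interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

\bibitem{Ya} K.~Yajima, \emph{Existence of solutions for Schr\"odinger evolution
equations}, Comm. Math. Phys. \textbf{110} (1987), 415--426.

\end{thebibliography}

\end{document}
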